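# Almost-Polynomial Speedups for Min-Plus OMv and the Multiphase Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

Many lower bounds for dynamic problems rest on Online Matrix-Vector Multiplication (OMv), on its generalization OuMv$_k$, and on Pătraşcu's Multiphase problem. For Boolean OMv, Larsen and Williams beat brute force by a factor of $2^{\Omega(\sqrt{\log n})}$. For the harder Min-Plus OMv problem, we know of only polylogarithmic savings in the literature.

We save a factor of $n^{\gamma}=2^{(\log n)^{1-o(1)}}$, where $\gamma=1/\mathrm{poly}(\log\log n)$, for arbitrary polynomially bounded integer weights. In particular:

- *Min-Plus OMv* can be solved in $O(n^{2-\gamma})$ worst-case time per vector, after $n^{2+o(1)}$ pre-processing time.
- A min-plus product $M\star v$ can be maintained under changes to single entries of $v$, with $O(n^{1-\gamma})$ amortized time per change and $O(n^{1-\gamma})$ time to read an entry.
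- The *$k$-Dimensional Erickson's problem* can be solved with $O(n^{k-1-\gamma})$ amortized update time and constant query time.

These randomized algorithms follow from a deterministic data structure for the Multiphase problem. Given $N\ge D^{\mathrm{poly}(\log\log D)}$ stored vectors in $\mathbb F_2^D$, it processes a new vector in time $N/D^{1/\mathrm{poly}(\log\log D)}$, which is less than one step per stored vector. It then returns any of the $N$ inner products in $D^{o(1)}$ time. The savings are subpolynomial, so we do not refute the OMv or OuMv$_k$ hypotheses.

## 1 Introduction

For many dynamic problems, the best known data structures do one of two things. They recompute all affected answers after each update, or they record the update and compute an answer from scratch when it is requested. Fine-grained complexity explains this by reductions from a few basic problems on which nothing better seems possible.

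This picture has recently changed. Alman and Vassilevska Williams [AV26] refuted the 3SUM and APSP hypotheses by computing selected entries of a thin matrix product faster than the product can be written down. Their algorithm needs many vectors at once, so it does not apply when vectors arrive one at a time. This paper studies three basic problems of the latter kind.

**OMv and OuMv$_k$.** In OMv [HKNS15], we pre-process an $n\times n$ Boolean matrix and then multiply it by vectors that arrive online. Jin and Xu [JX22] introduced the generalization OuMv$_k$. Here we pre-process a set $M\subseteq[n]^k$, and a query asks whether a product set $U^{(1)}\times\dots\times U^{(k)}$ meets $M$. They hypothesized that queries need $n^{k-o(1)}$ time, and derived tight lower bounds for a number of dynamic problems. Larsen and Williams [LW17] solve OMv in $n^2/2^{\Omega(\sqrt{\log n})}$ amortized time per vector, and this saving carries over to OuMv$_k$.

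**Min-Plus OMv.** The weighted version asks for the product
$$(M\star v)[a]=\min_z\,\big(M[a,z]+v[z]\big).$$
This is one step of the Bellman–Ford algorithm or of the Viterbi algorithm. It contains Boolean OMv, and $n$ queries compute a min-plus matrix product. Cairo, Farina and Rizzi [CFR16] gave an algorithm with $O(n^2/\log n)$ time per vector. Hu and Polak [HP24] showed that the bounded monotone case is equivalent to Boolean OMv. Their reduction does not cover general weights.

**The Multiphase problem.** A dynamic algorithm is usually asked for one entry of a product rather than for all of them. Pătraşcu [Păt10] captured this with a problem in three phases. We use its inner product version.

**Problem 1 (Multiphase).** Let $\mathbb F$ be a field.

- In Phase I, pre-process a matrix $A\in\mathbb F^{N\times D}$.
- In Phase II, process a vector $x\in\mathbb F^D$.
- In Phase III, given $a\in[N]$, return $(Ax)[a]$.

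One can spend $O(ND)$ time in Phase II, or $O(D)$ time in Phase III. Even a perfect OMv algorithm would still spend $\Omega(N)$ time in Phase II, just to write its output.

### 1.1 Our Contributions

Throughout, $\gamma=\gamma(n)=(\log\log n)^{-C}$ for a sufficiently large absolute constant $C$. All weights are integers of absolute value at most a given bound $n^{O(1)}$. Randomized algorithms are correct with high probability on any polynomially long sequence of operations, which may depend on earlier answers.

| Problem | Previous bound | Our bound | Reference |
|---|---|---|---|
| Min-Plus OMv, per vector | $n^2/\log n$ [CFR16] | $n^{2-\gamma}$ | Thm. 1.1 |
| Dynamic min-plus product, per operation | $\tilde O(n)$, trivial | $n^{1-\gamma}$ | Thm. 1.2 |
| Min-Plus OuMv$_k$, per query | $n^k/\log n$, from [CFR16] | $n^{k-\gamma}$ | Thm. 1.3 |
| $k$-Dimensional Erickson's problem, per update | $\tilde O(n^{k-1})$, see [JX22] | $n^{k-1-\gamma}$ | Thm. 1.3 |

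*Table 1: Our upper bounds for weighted problems, and the earlier bounds known to us.*

#### 1.1.1 Weighted Problems

**Min-Plus OMv.** Our first theorem handles general weights with a larger saving than [LW17] obtains in the Boolean case.

**Theorem 1.1.** *An $n\times n$ integer matrix $M$ can be pre-processed in $n^{2+o(1)}$ time so that, given any integer vector $v$, a randomized algorithm computes $M\star v$ in $O(n^{2-\gamma})$ worst-case time.*

The saving remains available when both the input and the output are accessed one entry at a time.

**Theorem 1.2.** *There is a randomized data structure for an $n\times n$ integer matrix $M$ and an integer vector $v$ with $n^{2+o(1)}$ pre-processing time. It changes any entry of $v$ in $O(n^{1-\gamma})$ amortized time, and returns any entry of $M\star v$ in $O(n^{1-\gamma})$ time.*

**OuMv$_k$ and Erickson's problem.** In Min-Plus OuMv$_k$, we pre-process an integer tensor $T$ indexed by $[n]^k$. A query gives vectors $u_1,\dots,u_k$ and asks for $\min_a\big(T[a]+\sum_i u_i[a_i]\big)$. Weights in $\{0,1\}$ already capture OuMv$_k$.

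In the $k$-Dimensional Erickson's problem [Păt10, JX22], an update increments all entries of $T$ that have a given value in a given coordinate, and a query asks for the largest entry. Under the OuMv$_k$ hypothesis, $O(n^{k-1-\varepsilon})$ update time and $O(n^{k-\varepsilon})$ query time cannot be achieved together for any constant $\varepsilon>0$ [JX22].

**Theorem 1.3.** *Fix $k\ge2$. With randomization and $n^{k+o(1)}$ pre-processing time:*

1. *Min-Plus OuMv$_k$ can be solved in $O(n^{k-\gamma})$ time per query.*
2. *The $k$-Dimensional Erickson's problem can be solved with $O(n^{k-1-\gamma})$ amortized update time and $O(1)$ query time, even if an update may add any nonnegative weight.*

#### 1.1.2 The Multiphase Problem

All of the above comes from one data structure. We state it over $\mathbb F_4$, which contains $\mathbb F_2$.

**Theorem 1.4.** *There is a constant $c$ such that the following holds for all $N$ and all $D\ge16$, with $\Lambda=D^{(\log\log D)^c}$. The Multiphase problem over $\mathbb F_4$ can be solved deterministically with*

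- *$O(N\Lambda)$ time in Phase I,*
- *$O\big(N/D^{1/(\log\log D)^8}+\Lambda\big)$ time in Phase II, and*
- *$O\big(D^{1/\log\log D}\big)$ time in Phase III.*

*The later phases never modify the tables built in Phase I.*

Since $\gamma\to0$, our results stop short of refuting the OMv hypothesis or its generalizations. They also leave open Pătraşcu's Multiphase conjecture, which concerns $N=\mathrm{poly}(D)$ and a Phase II time close to $D$. They do show that the $o(1)$ in the conjectured exponents for OMv, OuMv$_k$ and their weighted versions is at least $1/\mathrm{poly}(\log\log n)$. Whether $\gamma$ in Theorem 1.1 can be made constant remains open.

**Techniques.** We want to compute $Ax$ with about one table lookup per row, where each address contains only $\mathrm{polylog}\,D$ bits derived from $x$. The proof has three steps.

First, we build a gadget that replaces linear forms in $d$ variables by quadratic forms in roughly $\sqrt d$ variables, with almost no increase in the number of rows. The quadratic forms produce unwanted terms. Some cancel in pairs, because the field has characteristic two. The others lie in a fixed subspace of small dimension, and a few extra rows remove them.

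Second, we apply the gadget for $O(\log\log D)$ rounds. This turns $x$ into a tensor product of very short vectors, which can serve as an address.

Third, we observe that the map from lookups to outputs is a Kronecker product of matrices, each of which is an identity matrix with a few extra columns. Terms that use many extra columns involve few lookups in total, and Phase II evaluates them. Terms that use few extra columns involve few lookups per output, and Phase III evaluates them.

### 1.2 Further Related Works

Table lookups for matrix-vector multiplication go back to the Four Russians algorithm [ADKF70]. Williams [Wil07] used them to save a factor of $\log^2n$ over finite semirings. Kedlaya and Umans [KU11] obtained much larger savings from lookups for polynomial evaluation. In the cell-probe model, Boolean OMv is known to be truly subquadratic [LW17, CKL18].

That identities depending on the characteristic can beat every linear method was shown for index coding by Lubetzky and Stav [LS09], using set systems of Frankl and Wilson [FW81]. OpenAI's preprint on integer multiplication [Ope26] amortizes a finite gadget of this kind over many wires. These constructions led us to our gadget. Chukhin et al. [C+26] show that nonlinear gates can help in computing linear maps over $\mathbb F_2$.

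Our other ingredients are known. The blocks in Section 3 form a design in the sense of Nisan and Wigderson [NW94]. Splitting a Kronecker product by the number of low-rank factors is standard in work on matrix rigidity [Alm21], and the goal of dividing the work between a sublinear setup and fast entry queries follows [AV26]. Removing weights by scaling and by hashing modulo a prime follows the reductions of [Păt10, VW13, VX20].

On the lower bound side, Ko [Ko26] proves an unconditional $\Omega((\log n/\log\log n)^2)$ bound for the set disjointness version of the Multiphase problem. Ko and Weinstein [KW20] prove a polynomial bound for queries that may not return to the memory of Phase I after reading that of Phase II. Our queries do return to it: they read an address written in Phase II and follow it into a table from Phase I.

## 2 Preliminaries

We use the word-RAM, with word length logarithmic in the memory used. Logarithms are in base two, and $[n]=\{1,\dots,n\}$. We write $\mathbf 1_{E}$ for the indicator of a condition $E$.

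From now on $\mathbb F=\mathbb F_4$, and $\zeta\in\mathbb F$ is a primitive cube root of unity. Squaring is a bijection on $\mathbb F$, and $\sqrt y$ denotes its inverse applied to each entry of a vector $y$.

**Fact 2.1.** *If $S$ is a symmetric matrix over $\mathbb F$, then $x^{\mathsf T}Sx=\sum_zS[z,z]\,x_z^2$. A Kronecker product of symmetric matrices is symmetric, and its diagonal is the tensor product of their diagonals.*

We also need the standard estimates for binomial tails. Let
$$\mathrm{KL}(\alpha)=\alpha\log(3\alpha)+(1-\alpha)\log\tfrac{3(1-\alpha)}2 .$$

**Fact 2.2.** *Let $X$ be the number of zeros in a uniformly random element of $\mathbb Z_3^w$. If $\alpha\in[1/3,1/2]$ and $\alpha w$ is an integer, then*
$$\frac{2^{-w\mathrm{KL}(\alpha)}}{w+1}\le\Pr[X\ge\alpha w]\le2^{-w\mathrm{KL}(\alpha)}.$$
*On this interval, $\mathrm{KL}(\alpha)\ge2(\alpha-\frac13)^2$ and $0\le\mathrm{KL}'(\alpha)=\log\frac{2\alpha}{1-\alpha}\le9(\alpha-\frac13)$.*

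## 3 From Inner Products to Table Lookups

In this section, we express a matrix-vector product through lookups with short addresses. Section 3.1 constructs the gadget, and Section 3.2 iterates it.

### 3.1 The Gadget

**Definition 3.1.** A *$(b,b',\kappa)$-gadget* consists of:

- a finite set $\Omega$, partitioned into sets $R$ and $I$ with $|I|\le2^{-\kappa}|\Omega|$;
- a matrix $\Delta\in\mathbb F^{R\times\Omega}$ whose $R\times R$ submatrix is the identity;
- matrices $H_s\in\mathbb F^{2^{b'}\times2^b}$ and $P_s^{\rho,z}\in\mathbb F^{2^{b'}\times2^{b'}}$, for $s\in\Omega$, $\rho\in R$ and $z\in[2^b]$.

For all $\rho,\rho'\in R$ and $z\in[2^b]$, we require that the matrix
$$\sum_{s\in\Omega}\Delta[\rho',s]\;H_s^{\mathsf T}P_s^{\rho,z}H_s\tag{1}$$
is symmetric, and that its diagonal is $\mathbf 1_{\rho=\rho'}$ times the $z$-th unit vector.

Think of $R$ as the real rows and of $I$ as the extra rows. Row $s$ sees only the shorter vector $H_sx$, and $\Delta$ is the decoder.

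**Lemma 3.2.** *There is a constant $c_0\ge5$ with the following property. Let $L\ge32$ be a power of two, let $b\ge40\log L$ be an integer, and set*
$$\kappa=\lceil b/L\rceil+20\log L,\qquad b'=\big\lfloor b/2+c_0(b/L+\log L)\big\rfloor .$$
*Then a $(b,b',\kappa)$-gadget with $|\Omega|\le2^{O(bL^4)}$ can be constructed deterministically in $2^{O(bL^4)}$ time.*

*Proof.* Let $d=2^b$, $t=b+2$, $w=tL^2$ and $q=6L^2$. Let $U=[w]\times[q]$ and $\Omega=\mathbb Z_3^U$. For $a\in\mathbb Z_3^U$, define $\chi_a(s)=\zeta^{\langle a,s\rangle}$. Since $3$ is invertible in $\mathbb F$, these characters form a basis of $\mathbb F^\Omega$.

**Blocks.** A *block* is the graph of a function $[w]\to[q]$, viewed as a subset of $U$. The fraction of blocks that meet a given block in at least $t$ points is at most
$$\binom wtq^{-t}\le(e/6)^t<2^{-t}.$$
Since $3d<2^t$, we can greedily choose blocks $B_{z,i}$, for $z\in[d]$ and $i\in\mathbb Z_3$, such that any two share at most $t$ points.

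**A covering code.** Let $\mu=(b+\kappa+2)/2$. We have $\kappa\le b$, so $\mu\le t$. Let $\alpha\ge1/3$ be the smallest multiple of $1/w$ with $w\mathrm{KL}(\alpha)\ge\mu$, and let $\theta=\alpha w+4t$. Fact 2.2 gives $\alpha\le\frac13+\frac1L+\frac1w$, and hence $\theta/w\le\frac13+\frac2L$. By the minimality of $\alpha$ and the bound on $\mathrm{KL}'$,
$$w\,\mathrm{KL}(\theta/w)\le\mu+18(4t+1)/L.$$

Call two words in $\mathbb Z_3^w$ *close* if they agree in at least $\theta$ positions. Each word is close to a fraction $\pi\ge2^{-w\mathrm{KL}(\theta/w)}/(w+1)$ of all words. The greedy covering algorithm therefore finds a set $\mathcal C$ of at most $2w/\pi$ words such that every word is close to one of them.

Let $\mathcal K=\mathbb Z_3\times\mathcal C$. Using $\log w\le t/L+3\log L$, we get
$$\log|\mathcal K|\le\mu+O(t/L+\log w)\le b/2+O(b/L+\log L).$$
So $|\mathcal K|\le2^{b'}$ if $c_0$ is a large enough constant.

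For $k=(i,u)\in\mathcal K$, let $v(z,k)\in\mathbb Z_3^U$ be the vector that equals $u$ on $B_{z,i}$ and is zero elsewhere. Define
$$(H_sx)[k]=\sum_{z\in[d]}x_z\,\chi_{v(z,k)}(s),$$
and pad $H_s$ with zero rows so that it has $2^{b'}$ rows.

**The decoder.** Call $e\in\mathbb Z_3^U$ *exceptional* if, for some $z$ and $i$, it has at least $\theta-3t$ zeros on each of $B_{z,i}$ and $B_{z,i+1}$. Such a vector has at least $\theta-4t=\alpha w$ zeros on each of the disjoint sets $B_{z,i}$ and $B_{z,i+1}\setminus B_{z,i}$, which have size at most $w$. By Fact 2.2 and a union bound, the fraction of exceptional vectors is at most
$$3d\cdot2^{-2\mu}\le2^{-\kappa}.$$

Let $\mathcal E\subseteq\mathbb F^\Omega$ be the span of the characters $\chi_e$ with $e$ exceptional. By Gaussian elimination, find $I\subseteq\Omega$ such that restriction to $I$ is a bijection $\mathcal E\to\mathbb F^I$. Then $|I|=\dim\mathcal E\le2^{-\kappa}|\Omega|$. Let $R=\Omega\setminus I$.

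For $\phi\in\mathbb F^\Omega$, let $\phi^*$ be the element of $\mathcal E$ that agrees with $\phi$ on $I$, and let $\Delta\phi$ be the restriction of $\phi-\phi^*$ to $R$. This linear map vanishes on $\mathcal E$, and its $R\times R$ submatrix is the identity.

**The bilinear forms.** Fix $a\in\mathbb Z_3^U$ and $z\in[d]$. For each $i\in\mathbb Z_3$, choose $k_i=(i,u_i)\in\mathcal K$ such that $u_i$ is close to the restriction of $a$ to $B_{z,i}$. Regarding all expressions as functions of $s$, define
$$Y_i(x)=\chi_{-v(z,k_i)}\cdot(H_sx)[k_i]=x_z+E_i(x),\qquad\text{where}\quad E_i(x)=\sum_{z'\ne z}x_{z'}\,\chi_{v(z',k_i)-v(z,k_i)}.$$
Let $E=E_0+E_1+E_2$. Since $3=1$ in $\mathbb F$,
$$\chi_a\sum_{i\in\mathbb Z_3}Y_i(x)Y_{i+1}(x')=\chi_a\big(x_zx'_z+x_zE(x')+E(x)x'_z\big)+\chi_a\sum_{i\in\mathbb Z_3}E_i(x)E_{i+1}(x').\tag{2}$$

For each $s$, the left side is a bilinear form in $H_sx$ and $H_sx'$. The first term on the right is symmetric in $x$ and $x'$. Since $E(x)$ does not involve $x_z$, the diagonal of this term is $\chi_a(s)$ times the $z$-th unit vector.

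We claim that the second term lies in $\mathcal E$ for all $x$ and $x'$. It is a linear combination of characters $\chi_e$ with
$$e=a-v(z,k_i)-v(z,k_{i+1})+v(z',k_i)+v(z'',k_{i+1}),\qquad z',z''\ne z.$$
The vector $a-v(z,k_i)$ has at least $\theta$ zeros on $B_{z,i}$. Each of the other three summands is supported on a block different from $B_{z,i}$, so it changes at most $t$ of these positions. Thus $e$ has at least $\theta-3t$ zeros on $B_{z,i}$. Starting from $a-v(z,k_{i+1})$, the same argument applies to $B_{z,i+1}$. So $e$ is exceptional, which proves the claim.

Finally, given $\rho\in R$, write the indicator function of $\rho$ as $\sum_a\beta_a\chi_a$. Let $P_s^{\rho,z}$ be the matrix of the corresponding linear combination of the left sides of (2), as a form in $H_sx$ and $H_sx'$. Applying $\Delta$ removes all the second terms. Hence (1) is symmetric, and its diagonal is $\Delta[\rho',\rho]=\mathbf 1_{\rho=\rho'}$ times the $z$-th unit vector.

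All steps take time polynomial in $|\Omega|=3^{6tL^4}$. ∎

### 3.2 Iterating the Gadget

Fix an input dimension $2^\ell$. For a list of gadgets numbered $g=1,\dots,J$, we now write
$$\Omega=\prod_g\Omega_g,\qquad R=\prod_gR_g,\qquad\Delta=\bigotimes_g\Delta_g.$$
For the empty list, $\Omega=R$ is a single point and $\Delta=1$.

**Definition 3.3.** A *scheme of shape $(k,m,b)$* consists of a list of gadgets, maps $y_{s,f}\colon\mathbb F^{2^\ell}\to(\mathbb F^{2^b})^{\otimes m}$ for $s\in\Omega$ and $f\in[k]$, and vectors $Q_s^{\rho,z}\in\mathbb F^{2^{kmb}}$. For all $\rho,\rho'\in R$, $z\in[2^\ell]$ and $x\in\mathbb F^{2^\ell}$, we require
$$\sum_{s\in\Omega}\Delta[\rho',s]\;\big\langle Q_s^{\rho,z},\;y_{s,1}(x)\otimes\dots\otimes y_{s,k}(x)\big\rangle=\mathbf 1_{\rho=\rho'}\,x_z.\tag{3}$$
The tuple $h_s(x)=(y_{s,1}(x),\dots,y_{s,k}(x))$ is the *address* of $x$ at $s$.

**Lemma 3.4.** *Appending $km$ copies of a $(b,b',\kappa)$-gadget turns a scheme of shape $(k,m,b)$ into a scheme of shape $(2k,m,b')$.*

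*Proof.* Denote the sets and the decoder of the new gadget by $\hat\Omega$, $\hat R$ and $\hat\Delta$. For $\sigma\in\hat\Omega^m$, $\tau\in\hat R^m$ and $e\in[2^b]^m$, let
$$H_\sigma=\bigotimes_{i=1}^mH_{\sigma_i},\qquad P_\sigma^{\tau,e}=\bigotimes_{i=1}^mP_{\sigma_i}^{\tau_i,e_i}.$$
The matrix $\sum_\sigma\hat\Delta^{\otimes m}[\tau',\sigma]\,H_\sigma^{\mathsf T}P_\sigma^{\tau,e}H_\sigma$ is a Kronecker product of $m$ matrices of the form (1). Evaluate its quadratic form at $\sqrt y$, for any $y\in(\mathbb F^{2^b})^{\otimes m}$. Fact 2.1 gives
$$\sum_\sigma\hat\Delta^{\otimes m}[\tau',\sigma]\;\big\langle P_\sigma^{\tau,e},\;H_\sigma\sqrt y\otimes H_\sigma\sqrt y\big\rangle=\mathbf 1_{\tau=\tau'}\,y[e].\tag{4}$$

Positions of the new scheme have the form $\bar s=(s,\sigma_1,\dots,\sigma_k)$, and real rows have the form $\bar\rho=(\rho,\tau_1,\dots,\tau_k)$. Here each $\sigma_f$ lies in $\hat\Omega^m$ and each $\tau_f$ lies in $\hat R^m$. Define
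$$y_{\bar s,2f-1}(x)=y_{\bar s,2f}(x)=H_{\sigma_f}\sqrt{y_{s,f}(x)},\qquad Q_{\bar s}^{\bar\rho,z}=\sum_{e_1,\dots,e_k}Q_s^{\rho,z}[e_1,\dots,e_k]\;\bigotimes_{f=1}^kP_{\sigma_f}^{\tau_f,e_f}.$$

To verify (3), fix $s$ and first sum over $\sigma_1,\dots,\sigma_k$. For each choice of $e_1,\dots,e_k$, this sum factors into $k$ instances of (4). The result is
$$\Delta[\rho',s]\cdot\prod_f\mathbf 1_{\tau_f=\tau'_f}\cdot\big\langle Q_s^{\rho,z},\;y_{s,1}(x)\otimes\dots\otimes y_{s,k}(x)\big\rangle.$$
Now sum over $s$ and apply (3) for the old scheme. ∎

Each round doubles the number of factors. We therefore need $b'$ to be very close to $b/2$, so that $kmb$ stays within a constant factor of $\ell$ over all rounds.

**Proposition 3.5.** *Let $\ell$ be sufficiently large, and let $L$ be the power of two with $\log\ell\le L<2\log\ell$. There is a scheme whose gadgets come from Lemma 3.2 with this $L$, such that:*

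1. *their parameters satisfy $\max_gb_g=O(\ell/L^{16})$ and $\sum_gb_g=O(\ell L)$;*
2. *every address has at most $\ell L^{O(1)}$ bits.*

*The scheme can be constructed in $2^{\ell L^{O(1)}}$ time. Given $x$, all addresses $h_s(x)$ can be computed within the same bound.*

*Proof.* Start with the empty list of gadgets and the shape $(1,L^{16},\lceil\ell/L^{16}\rceil)$. The single factor is $x$ padded with zeros, and the vectors $Q$ are unit vectors. In each round, apply Lemma 3.4 with the gadget that Lemma 3.2 gives for the current $b$. There are two stages.

- While $m>1$, we follow each round by merging the $m$ tensor coordinates of each factor in pairs. The shape changes from $(k,m,b)$ to $(2k,m/2,2b')$.
- Once $m=1$, we continue while $b>8c_0\log L$. The shape changes from $(k,1,b)$ to $(2k,1,b')$.

In both stages, a round multiplies the quantity $\nu=kmb$ by
$$\frac{2b'}b\le1+\frac{2c_0}L+\frac{2c_0\log L}b.$$
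Initially $\nu\le2\ell$.

The first stage has $16\log L$ rounds. Since $2b'\ge b$, the value of $b$ does not decrease during it, so $b\ge L\log L$ throughout for large $\ell$. Thus Lemma 3.2 applies, and $\nu$ grows by a factor of $O(1)$.

In the second stage, Lemma 3.2 applies because $8c_0\ge40$. For $L\ge8c_0$ we have $b'\le3b/4$. So there are $O(L)$ rounds, and the terms $(\log L)/b$ are bounded by a geometric series with sum $O(1)$. Again $\nu$ grows by a factor of $O(1)$.

Hence $\nu=O(\ell)$ at all times. Each of the $O(L)$ rounds adds $\nu$ to $\sum_gb_g$. Until the second stage begins, $km=L^{16}$, so $b=O(\ell/L^{16})$. Afterwards $b$ decreases. This proves the first item.

At the end, $m=1$, $k\le\nu=O(\ell)$ and $2^b\le L^{8c_0}$. An address consists of $k2^b$ field elements, which proves the second item.

Finally, $|\Omega|\le2^{O(L^4\sum_gb_g)}=2^{O(\ell L^5)}$, and every vector in the construction has $2^{O(\ell)}$ entries. So everything can be computed explicitly within the stated time. ∎

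## 4 The Multiphase Problem

In this section, we prove Theorem 1.4. Proposition 3.5 already gives $Ax$ from about $N$ lookups. We now show that Phase II needs only a small fraction of these lookups, and that each output needs few others.

*Proof of Theorem 1.4.* If $D$ is bounded by a constant, we compute the inner product directly in Phase III. Otherwise, let $\ell=\lceil\log D\rceil$, pad $A$ and $x$ with zeros, and take the scheme from Proposition 3.5. We choose $c$ so that $\Lambda$ exceeds each bound of the form $2^{\ell L^{O(1)}}$ below.

**Parameters.** Let $G=2^{\ell/L^7}$. For a gadget $g\in[J]$ and a set $S\subseteq[J]$, define
$$\lambda_g=2^{\kappa_g/2},\qquad\lambda(S)=\prod_{g\in S}\lambda_g.$$
Then $|I_g|\le|\Omega_g|/\lambda_g^2$ and $L^{10}\,2^{b_g/(2L)}\le\lambda_g\le2^{b_g}$. Lemma 3.2 and Proposition 3.5 give
$$J=O(\ell L)=G^{o(1)},\qquad\lambda_g\le G,\qquad|\Omega_g|\le2^{O(\ell/L^{12})}=G^{o(1)},\qquad|\Omega_g|\le\lambda_g^{O(L^5)}.\tag{5}$$
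Moreover,
$$Z:=\sum_{S\subseteq[J]}\frac1{\lambda(S)}=\prod_g\Big(1+\frac1{\lambda_g}\Big)\le\exp(J/L^{10})=G^{o(1)}.\tag{6}$$
Since $(1-\lambda_g^{-2})^{-1}\le1+\lambda_g^{-1}$, we also have $|\Omega|\le Z|R|$.

**Splitting the decoder.** Write $\Delta_g=E_g+C_g$, where $E_g[\rho,s]=\mathbf 1_{\rho=s}$ and $C_g$ is zero outside the columns $I_g$. Expanding the Kronecker product gives one term for each $S\subseteq[J]$, with $C_g$ in the coordinates of $S$ and $E_g$ in the others.

Call $S$ *light* if $\lambda(S)\le G$. Call it *critical* if it is not light but $S\setminus\{\max S\}$ is light. Every set that is not light has exactly one critical initial segment. Grouping the terms by this segment gives
$$\Delta=\sum_{S\text{ light or critical}}\Delta^S,\qquad\Delta^S=\bigotimes_g\begin{cases}C_g&\text{if }g\in S,\\\Delta_g&\text{if $S$ is critical and }g>\max S,\\E_g&\text{otherwise.}\end{cases}\tag{7}$$
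Every set in this sum has $\lambda(S)\le G^2$. By (6), there are at most $G^2Z$ such sets.

**Phase I.** Construct the scheme and list the light and critical sets. Split the rows of $A$ into $\lceil N/|R|\rceil$ groups, each indexed by $R$, padding the last group with zero rows. For each group, each $s\in\Omega$, and each possible address $h=(y_1,\dots,y_k)$, store
$$T_s[h]=\sum_{\rho\in R}\sum_zA[\rho,z]\;\big\langle Q_s^{\rho,z},\;y_1\otimes\dots\otimes y_k\big\rangle.$$
This takes $2^{\ell L^{O(1)}}$ time per group, and $O(N\Lambda)$ time in total.

For a fixed group and a vector $x$, define $\phi\in\mathbb F^\Omega$ by $\phi[s]=T_s[h_s(x)]$. By (3), $\Delta\phi$ is the part of $Ax$ that belongs to this group. We never compute all of $\phi$.

**Phase II.** Compute $h_s(x)$ for every $s\in\Omega$, in $O(\Lambda)$ time. All groups share these addresses. Afterwards, any entry of any group's vector $\phi$ can be read in constant time.

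For each group and each critical set $S$, read the entries $\phi[s]$ such that

- $s_g\in I_g$ for $g\in S$, and
- $s_g\in R_g$ for $g\notin S$ with $g<\max S$.

There are at most $|\Omega|/\lambda(S)^2$ of them. Apply $\Delta_g$ to this array along each coordinate $g>\max S$ in turn. Store the result $\phi_S$, which is indexed by $I_g$ in the coordinates of $S$ and by $R_g$ in all others.

The array never grows during this process, and each coordinate costs $O(|\Omega_g|)$ field operations per entry. By (5) and (6), the time for one group is at most
$$G^{o(1)}\sum_{S\text{ critical}}\frac{|\Omega|}{\lambda(S)^2}\le G^{o(1)}\cdot\frac{|\Omega|\,Z}G\le\frac{|R|}{G^{1-o(1)}}.$$
So Phase II takes $O(N/\sqrt G+\Lambda)$ time. For large $D$, we have $\sqrt G\ge D^{1/(\log\log D)^8}$.

**Phase III.** Suppose the requested row is $\rho$ in some group. For a light set $S$, let $\phi_S$ denote $\phi$ itself. For $i\in\prod_{g\in S}I_g$, let $\rho^{S\leftarrow i}$ be $\rho$ with its coordinates in $S$ replaced by $i$. By (7),
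$$(\Delta\phi)[\rho]=\sum_{S\text{ light or critical}}\ \ \sum_{i\in\prod_{g\in S}I_g}\Big(\prod_{g\in S}C_g[\rho_g,i_g]\Big)\,\phi_S\big[\rho^{S\leftarrow i}\big].$$
Each value of $\phi_S$ here is either a single table lookup or was stored in Phase II.

By (5), the inner sum has at most $\lambda(S)^{O(L^5)}\le G^{O(L^5)}$ terms. There are at most $G^2Z$ sets $S$. The total time is therefore
$$G^{O(L^5)}=2^{O(\ell/L^2)}\le O\big(D^{1/\log\log D}\big).\qquad∎$$

## 5 Weighted Problems

In this section, we derive Theorems 1.1 to 1.3. We hash the weights modulo a prime $p$ and create $p$ copies of each row, one for every possible target. Only a few copies of a row are ever queried, but we do not know in advance which ones. This is why Phase II must take less than one step per row.

Let $c$ be the constant in Theorem 1.4, and let $\gamma_0=(\log\log n)^{-(c+10)}$. We will take $C=c+11$, so that $\gamma=\gamma_0/\log\log n$.

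Every query below has a unique correct answer. Until the first error, an adaptive sequence of operations thus coincides with the sequence produced by correct answers, which is independent of our random choices. It therefore suffices to bound the error probability of a fixed query and take a union bound.

### 5.1 Exact-Weight Queries

**Problem 2 (Exact-Weight Queries).** Pre-process an $n\times n$ integer matrix $M$, and support the following operations:

- *Load* an integer vector $v$.
- Given a row $a$, an integer target $\tau$, and a set $X\subseteq[n]$ of excluded columns, *test* whether some $z\notin X$ has $M[a,z]+v[z]=\tau$. We call such a $z$ a *witness*.

**Lemma 5.1.** *Problem 2 has a randomized data structure with $n^{2+o(1)}$ pre-processing time. A load takes $\tilde O(n^{2-\gamma_0})$ time and a test takes $\tilde O(n^{1-\gamma_0}+|X|)$ time, both in the worst case.*

*Proof.* Set
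$$V=2^{\lfloor\log n/(\log\log n)^{c+1}\rfloor},\qquad D=V^2,\qquad g=\big\lfloor V^{1/(\log\log D)^8}\big\rfloor,\qquad B=\lfloor V/g\rfloor.$$
For large $n$, we have $\Lambda\le n^{2/\log\log n}$ and $n^{\gamma_0}\le g\le V^{o(1)}$. With these parameters, Phase II of Theorem 1.4 takes $O(N/g^2+\Lambda)$ time and Phase III takes $V^{o(1)}$ time.

**Pre-processing.** Split the columns into $\lceil n/B\rceil$ intervals of length at most $B$. For every interval $\beta$ and every prime $p\in(V/2,V]$, define a matrix with rows $(a,r)\in[n]\times\mathbb Z_p$ and columns $(z,j)\in\beta\times\mathbb Z_p$ by
$$A_{\beta,p}[(a,r),(z,j)]=\mathbf 1_{M[a,z]+j\,\equiv\,r\pmod p}.$$
It has at most $nV$ rows and at most $D$ columns. Run Phase I on all these matrices. This takes $O(n^2V^2\Lambda)=n^{2+o(1)}$ time.

**Loading.** We prepare $O(\log n)$ independent trials. In one trial, choose a uniformly random prime $p\in(V/2,V]$ and a uniformly random $\xi\in\mathbb F^n$. For each interval $\beta$, run Phase II on $A_{\beta,p}$ with the vector
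$$x_\beta[(z,j)]=\xi_z\cdot\mathbf 1_{v[z]\,\equiv\,j\pmod p}.$$
One trial takes $O\big((n/B)(nV/g^2+\Lambda)\big)=O(n^2/g)$ time.

**Testing.** Fix a trial. Call $z\notin X$ a *candidate* if $M[a,z]+v[z]\equiv\tau\pmod p$. For each $\beta$, run Phase III on the row $(a,\tau\bmod p)$ and subtract the contributions of the columns in $X\cap\beta$. This gives the sum of $\xi_z$ over the candidates in $\beta$. *Flag* $\beta$ if the sum is nonzero. An interval with no candidate is never flagged, and an interval with a candidate is flagged with probability $3/4$ over $\xi$.

There are $\Omega(V/\log V)$ primes in $(V/2,V]$, and only $O(\log n/\log V)$ of them divide a given nonzero integer of absolute value $n^{O(1)}$. So the expected number of candidates that are not witnesses is $O(n\log n/V)$. By Markov's inequality, for a suitable $K=O(n\log n/V)$ there are at most $K$ of them with probability at least $1/2$.

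Scan the first $K+1$ flagged intervals, or all of them if there are fewer. Answer yes if some trial finds a witness. A yes answer is always correct.

Suppose a witness exists. With probability at least $\frac12\cdot\frac34$, at most $K$ candidates are not witnesses and the interval of this witness is flagged. In that case at most $K$ flagged intervals lack a witness, so the scan finds one. Hence $O(\log n)$ trials give any desired inverse-polynomial error probability.

The time for one trial is
$$O\big((n/B)\,V^{o(1)}+|X|+KB\big)=O\big(n\log n/g+|X|\big).\qquad∎$$

### 5.2 Min-Plus Products

**Lemma 5.2.** *Within the bounds of Lemma 5.1, we can also answer the following query: given $a\in[n]$ and $X\subsetneq[n]$, return $\min_{z\notin X}\big(M[a,z]+v[z]\big)$.*

*Proof.* After shifting all weights by the given bound, we may assume they lie in $[0,2^h)$ for some $h=O(\log n)$. For $0\le i<h$, apply Lemma 5.1 to the matrix $\lfloor M/2^i\rfloor$ and load the vector $\lfloor v/2^i\rfloor$. Let
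$$u_i=\min_{z\notin X}\big(\lfloor M[a,z]/2^i\rfloor+\lfloor v[z]/2^i\rfloor\big).$$
Then $u_h=0$ and $2u_{i+1}\le u_i\le2u_{i+1}+2$. So two tests determine $u_i$ from $u_{i+1}$, and $2h$ tests determine the answer $u_0$. ∎

*Proof of Theorem 1.1.* Load $v$, and query all $n$ rows with $X=\emptyset$. This takes $\tilde O(n^{2-\gamma_0})\le O(n^{2-\gamma})$ time. ∎

*Proof of Theorem 1.2.* Load the current vector during pre-processing, and again after every $\lceil n^{1-\gamma_0/2}\rceil$ updates. This costs $\tilde O(n^{1-\gamma_0/2})$ amortized time per update. Maintain the set $X$ of positions changed since the last load.

To answer a query for row $a$, use Lemma 5.2 for the columns outside $X$, and examine the columns in $X$ directly. This takes $\tilde O(n^{1-\gamma_0/2})$ time. Both bounds are $O(n^{1-\gamma})$. ∎

### 5.3 OuMv$_k$ and the $k$-Dimensional Erickson's Problem

*Proof of Theorem 1.3.* For the first part, fixing the last $k-2$ coordinates of $T$ gives $n^{k-2}$ matrices. Pre-process each with Theorem 1.1. Given a query, multiply each matrix by $u_2$. To each of the $n^{k-1}$ resulting values, add the matching entries of the other vectors, and return the minimum. The time is $O(n^{k-\gamma})$.

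For the second part, keep the original tensor $T$ unchanged. Let $u_i[j]$ be the total amount added so far to the entries whose $i$-th coordinate is $j$. The current value at position $a$ is then $T[a]+\sum_iu_i[a_i]$.

Number the coordinates cyclically. For each $i$, and each way of fixing the coordinates other than $i$ and $i+1$, keep one copy of the data structure from Theorem 1.2. Its matrix is the corresponding slice of $-T$, with coordinate $i$ indexing the rows and coordinate $i+1$ indexing the columns. Its vector is $-u_{i+1}$.

Suppose an update increases $u_i[j]$. First change this entry in the $n^{k-2}$ data structures whose vector is $-u_i$. Then query row $j$ in the $n^{k-2}$ data structures whose rows are indexed by coordinate $i$. Negate each answer and add the entries of the remaining vectors, which are constant along that row. The largest result is the maximum over all positions whose $i$-th coordinate is $j$.

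These are the only entries that changed, and none of them decreased. So the new global maximum is the larger of this value and the old global maximum. We store it, and a query reads it in constant time. The amortized update time is $O(n^{k-2}\cdot n^{1-\gamma})=O(n^{k-1-\gamma})$. ∎
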